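\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcounter{punct}[section]
\renewcommand{\thepunct}{\thesection.\arabic{punct}}
\newcommand{\punct}[1]{\smallskip\refstepcounter{punct}{\bf\thepunct. #1.}}
\newcommand{\step}[1]{\smallskip{\sc Step #1.}}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\jd}{jd}
\DeclareMathOperator{\diag}{diag}
\def\C{\mathbb C}
\def\P{\mathbb P}
\def\cO{\mathcal O}
\def\cE{\mathcal E}
\def\cQ{\mathcal Q}
\def\cM{\mathcal M}
\def\PGL{\mathrm{PGL}}
\def\SL{\mathrm{SL}}
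\def\le{\leqslant}
\def\ge{\geqslant}

\begin{document}

\begin{center}
\bf\Large On continuity of Schwartz densities at stable bundles\\
and singularities of schemes of line subsheaves
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

{\small Braverman and Kazhdan conjectured that a Schwartz $\kappa$-density,
$\kappa\ge1/2$, on the stack of $G$-bundles on a curve over a local field is
continuous on the locus of stable bundles. We prove this for $\PGL_2$ and $\SL_2$,
in every genus $g\ge2$ and over every local field of characteristic zero, and we
disprove it for $\PGL_n$, $n\ge3$. We also prove the accompanying conjecture of
Kazhdan and Polishchuk: the invertible subsheaves of degree $0$ in a stable bundle
of rank $2$ and degree $2g-1$ form an irreducible variety of dimension $g$ with
rational singularities. The main tool is the passage to roots and residues that
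Neretin used to evaluate the complex Selberg integral.}

\section{Results of the paper}

Let $F$ be a local field of characteristic zero, and let $X$ be a smooth projective
geometrically connected curve over $F$ of genus $g\ge2$. For a split semisimple group
$G$, let $\Bun$ be the stack of $G$-bundles on $X$. Its canonical bundle $\omega$ has
fibers $\omega(P)=\det R\Gamma(X,\ad P)$. A \emph{chart} is a smooth morphism
$p:Y\to\Bun$ from a smooth variety, and $\omega_p$ is its relative canonical bundle.

Recall (Braverman, Kazhdan \cite[Section 2]{BK}) that a \emph{Schwartz
$\kappa$-density} is represented by a smooth compactly supported section $f$ of
$|p^*\omega|^\kappa\otimes|\omega_p|$ on $Y(F)$. Its value at a bundle $P$ is the
integral over the fiber $Y_P=Y\times_{\Bun}\{P\}$,
\begin{equation}\label{eq:I}
I_f(P)=\int_{Y_P(F)}f\ \in\ |\omega(P)|^\kappa .
\end{equation}
The integrand need not have compact support even if $P$ is stable, because a stable
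bundle can degenerate to an unstable one. The survey \cite{BK} states the following
two conjectures (Conjectures 3.5(2) and 3.6 there).

\smallskip

{\sc Conjecture A.} \emph{For $\kappa\ge1/2$, the section $I_f$ extends continuously
from the locus of very stable bundles to the locus of all stable bundles.}

\smallskip

{\sc Conjecture B.} \emph{Let $E$ be a stable bundle of rank $2$ and degree $2g-1$.
The scheme $F_E$ of pairs $(L,s)$, where $L\in\Pic^0X$ and $s\in\P H^0(E\otimes L)$, is
irreducible, has dimension $g$, and has rational singularities.}

\smallskip

Conjecture B is due to Kazhdan and Polishchuk. It was proposed as a route to
Conjecture A for $\PGL_2$, through a theorem of Aizenbud and Avni \cite{AA}. In this
way boundedness of $I_f$ near stable bundles of odd degree was obtained in
\cite{KP1} for non-archimedean $F$, when $g=2$ or when $g=3$ and $X$ is not
hyperelliptic. Further results on $F_E$ are in Debarre \cite{Deb}. To our
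knowledge, both conjectures have remained open in general.

\punct{Some notation}
We write $|\cdot|$ for the normalized absolute value of $F$. For a vector or a
matrix, $\|\cdot\|$ is the largest absolute value of an entry. The signs $\lesssim$
and $\asymp$ mean inequalities up to positive constants. A section on the stable
locus is \emph{continuous} if it is continuous on every chart of that locus. We put
$\Lambda(N)=\det R\Gamma(X,N)$, and $K$ is the canonical bundle of $X$.

Let $S$ be an invertible subsheaf of a bundle $E$ of rank $2$. Let $D$ be the divisor
of zeros of $S\to E$, so that $S_0=S(D)$ is a subbundle. We denote
\begin{gather*}
\delta=\deg E-2\deg S,\qquad d=\deg D,\\
M_0=\mathcal{H}om(S_0,E/S_0),\qquad \delta_0=\deg M_0=\delta-2d .
\end{gather*}
If $E$ is stable, then $\delta_0>0$. The invertible subsheaves with a given $\delta$
form a projective Quot scheme $Q_\delta(E)$, whose tangent space at $S$ is
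$\Hom(S,E/S)$. In Conjecture B we have $F_E=Q_{2g-1}(E)$.

\punct{Roots and residues}
Let $a$ be a monic polynomial of degree $d$ with roots $u_\alpha$, and let $\deg b<d$.
If the roots are distinct, then
\begin{equation}\label{eq:fraction}
\frac{b(z)}{a(z)}=\sum_{\alpha=1}^d\frac{x_\alpha}{z-u_\alpha},\qquad
\Res(a,b)=\prod_{\alpha=1}^d b(u_\alpha)=\prod_{\alpha=1}^d x_\alpha\,a'(u_\alpha).
\end{equation}
Neretin \cite[Lemma 2.2]{Ner}, adapting an argument of Anderson \cite{And},
evaluates the complex Selberg integral by taking the residues of such a fraction as
new variables. Since he integrates over the whole field, the substitution is a finite
covering with no interlacing conditions. The Vandermonde factors cancel against the
Jacobian, and the resultant becomes a monomial.

We apply this idea to \eqref{eq:I}. In rank $2$, the fiber $Y_P$ of a suitable chart is
compactified by subsheaves with zeros. Near a subsheaf with $d$ zeros, the
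degenerating part of the data is a fraction $b/a$. The singularity of the integrand is
controlled by $\Res(a,b)$, and the global geometry of $X$ enters through
$h^1(M_0)$ relations among the residues.

\punct{Results of the paper}

\begin{theorem}\label{th:1}
Let $G=\PGL_2$ or $\SL_2$, and let $\kappa\ge1/2$. For every Schwartz
$\kappa$-density $f$, the integral \eqref{eq:I} converges absolutely at every stable
bundle, and $I_f$ is continuous on the stable locus.
\end{theorem}

In higher rank Conjecture A is false.

\begin{theorem}\label{th:2}
Let $G=\PGL_n$, $n\ge3$, and let $X(F)\ne\varnothing$. Put
$$
m=n-\Bigl\lceil\frac{n-1}{g}\Bigr\rceil\ \ge 2 .
$$
There is a stable bundle $P_0$ with the following property. For every
$\kappa\le(m-1)/2$ there is a Schwartz $\kappa$-density $f\ge0$ such that
$I_f(P)\to\infty$ as $P\to P_0$. In particular, Conjecture {\rm A} fails for
$\kappa=1/2$.
\end{theorem}

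Conjecture B holds for all curves, including hyperelliptic ones.

\begin{theorem}\label{th:3}
Let $X$ be a smooth projective curve of genus $g\ge2$ over an algebraically closed
field of characteristic zero. For every stable bundle $E$ of rank $2$ and degree
$2g-1$, the scheme $F_E$ is an integral local complete intersection of dimension $g$
with rational singularities.
\end{theorem}

{\sc Remarks.} a) The proof of Theorem \ref{th:1} does not use Theorem \ref{th:3}. It
is a direct estimate, and it covers archimedean fields and bundles of even degree.

\smallskip

b) Since $m\ge n/2$, Conjecture A fails for any given $\kappa\ge1/2$ as soon as
$n\ge4\kappa+2$. \hfill$\boxtimes$

\punct{Schwartz densities and large families of subbundles}
The integrals \eqref{eq:I} come from the analytic Langlands correspondence of
Etingof, Frenkel, and Kazhdan \cite{EFK}. There Hecke operators act on
half-densities, and the Schwartz space with $\kappa=1/2$ is a natural space that they
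preserve. For rank $2$ and non-archimedean $F$, Braverman, Kazhdan, and Polishchuk
\cite{BKP} proved that $I_f$ is locally constant on the very stable locus. Square
integrability of $I_f$ is a separate part of \cite[Conjecture 3.5]{BK}; see Kazhdan,
Polishchuk \cite{KP2} for parabolic bundles on $\P^1$. We do not consider it here.

All three theorems turn on how large a family of subbundles of a stable bundle can
be. In rank $2$ this is limited by Clifford's theorem. The required statement,
Lemma \ref{l:families}, contains the finiteness theorem of Lange and Narasimhan
\cite{LN} for subbundles with $\delta=1$, and its proof uses an argument of Paranjape
and Ramanan \cite{PR}. In rank $n\ge3$, a stable bundle of degree $1$ can contain
$\cO^m$, and hence a projective space of line subbundles of degree $0$. This produces
Theorem \ref{th:2}.

The charts formed by extensions of line bundles are standard in this subject, cf.\
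\cite{BKP}, \cite{KP1}. The last step in the proof of Theorem \ref{th:3} rests on
Musta\c t\u a's criterion \cite{Mus1}. It uses a stratification of the jets of the
Picard variety by elementary divisors, as Zhu \cite{Zhu} did for Brill--Noether loci.

We leave open Conjecture A for the other groups, and the description of all stable
$\PGL_n$-bundles at which \eqref{eq:I} diverges.

\section{Estimates of integrals}

\punct{The resultant integral}
Let $a$ range over monic polynomials of degree $d$ over $F$, and $b$ over polynomials
of degree $<d$. Let $da\,db$ be the Haar measure on their coefficients. The resultant
$\Res(a,b)$ is the determinant of multiplication by $b$ in $F[z]/(a)$.

\begin{proposition}\label{p:res}
For every $\sigma>0$, the function $|\Res(a,b)|^{\sigma-1}$ is integrable over
bounded sets.
\end{proposition}

{\sc Proof.} First let $F=\C$. Take as variables the roots $u_\alpha$ and the rescaled
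residues $\beta_\alpha=x_\alpha a'(u_\alpha)=b(u_\alpha)$ of \eqref{eq:fraction}. Away
from the diagonals, $(u,\beta)\mapsto(a,b)$ is a covering with $d!$ sheets. The
Jacobians of $u\mapsto a$ and of $b\mapsto\beta$ both equal
$\pm\prod_{\alpha<\gamma}(u_\alpha-u_\gamma)$. So the total Jacobian is $\pm1$, and
\begin{equation}\label{eq:subst}
|\Res(a,b)|^{\sigma-1}\,da\,db=\prod_{\alpha=1}^d
|\beta_\alpha|^{\sigma-1}\,du_\alpha\,d\beta_\alpha .
\end{equation}
If $(a,b)$ is bounded, so is $(u,\beta)$. This proves the claim.

For general $F$ we sort the separable $a$ by the isomorphism class of the \'etale
algebra $\mathbb A=F[z]/(a)$, as in \cite{FZ}. There are finitely many classes. For
each class, a generator $u$ of $\mathbb A$ and an element $\beta\in\mathbb A$ determine
the characteristic polynomial $a$ of $u$ and the polynomial $b$ with $b(u)=\beta$.
Over $\overline F$ this is the previous map, so its Jacobian in $F$-linear coordinates
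is a nonzero constant. Finally, $\Res(a,b)=N_{\mathbb A/F}(\beta)$, and
$|N_{\mathbb A/F}(\beta)|^{\sigma-1}$ is locally integrable on $\mathbb A$.
\hfill$\square$

\punct{Families of line subbundles}
In this subsection the ground field is algebraically closed. Let $0\le r\le g-2$. By
Clifford's theorem, a line bundle of degree $2r+1$ has $h^0\le r+1$. We call it
\emph{extremal} if equality holds. We call a bundle $E$ of rank $2$
\emph{exceptional} if, for some such $r$, it has a family of line subbundles with
$\delta=2r+1$ of dimension at least $r+1$.

\begin{lemma}\label{l:families}
An exceptional bundle has the form $N\oplus(N\otimes M)$, where $N$ is a line bundle
and $M$ is extremal.
\end{lemma}

{\sc Proof.} Fix an irreducible family as in the definition. Let $W$ be the set of
extremal bundles of degree $2r+1$. By Martens' theorem \cite[Section IV.5]{ACGH} and
Serre duality, $W$ is either finite or a copy of $X$.

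\step1 The tangent space at a member $S$ of the family is
$H^0(\det E\otimes S^{-2})$. Hence $\det E\otimes S^{-2}\in W$, and the closure
$\Gamma$ of the image of the family in $\Pic X$ has dimension at most $1$.

Suppose that $\Gamma$ is a curve. Then $h^0(E\otimes S'^{-1})\ge r+1$ for
$S'\in\Gamma$. Let $S\subset E$ be a member with $S\not\cong S'$. The wedge product with
$S\to E$ embeds $H^0(E\otimes S'^{-1})$ in
$H^0(\det E\otimes S^{-1}\otimes S'^{-1})$. Therefore $\Gamma+\Gamma$ lies in a
translate of $-W$. So $\Gamma+\Gamma$ is a curve isomorphic to $X$, and it is invariant
under the infinitely many translations in $\Gamma-\Gamma$. This is impossible for
$g\ge2$.

Thus $\Gamma=\{S\}$. The bundle $\cE=E\otimes S^{-1}$ has degree $2r+1$, is generically
generated by its sections, and has $h^0(\cE)\ge r+2$.

\step2 Consider any line subbundle $L_2\subset\cE$ of positive degree, with quotient
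$L_1$. Since $L_1$ has a section, both degrees lie in $[0,2g-3]$, and
$h^0(L_i)\le\frac12\deg L_i+1$. One of the degrees is odd, so
$h^0(L_1)+h^0(L_2)\le r+2$. Hence equality holds, and all sections of $L_1$ lift to
$\cE$. By the equality case of Clifford's theorem, one of the following occurs:
\begin{itemize}
\item[(i)] $L_1=\cO$ and $L_2$ is extremal;
\item[(ii)] $X$ is hyperelliptic with pencil $A$, and
$\{L_1,L_2\}=\{A^i,A^j(x)\}$ with $i+j=r$.
\end{itemize}

\step3 We show that $\cE$ is unstable. Let $r\ge1$. The decomposable vectors in
$\wedge^2H^0(\cE)$ form a cone of dimension at least $2r+1>h^0(\det\cE)$. So two
independent sections lie in one line subbundle $L_2$. In case (i) this subbundle
destabilizes $\cE$.

It remains to treat case (ii), where $\det\cE=A^r(x)$, and the case $r=0$, where
$\det\cE=\cO(x)$. All sections of $\det\cE$ vanish at $x$, so vanishing at $x$ is at most
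one condition on $H^0(\cE)$. In case (ii), a section of $\det\cE$ that vanishes at a
general point also vanishes at the conjugate point. Hence the evaluation maps of
$H^0(\cE)$ at these two points have the same kernel, and vanishing at both is two
conditions. Take $\lfloor(r+1)/2\rfloor$ general conjugate pairs, together with $x$ if
$r$ is even. These $r+1$ points impose at most $r+1$ conditions. So $\cE$ has a line
subbundle of degree at least $r+1$.

\step4 Apply Step 2 to the destabilizing subbundle $L_2$. In both cases
$M=L_2L_1^{-1}$ is extremal. In case (i) the extension splits, because the section of
$L_1$ lifts. In case (ii) the extension class is a functional on $H^0(KM^{-1})$ that
vanishes on $H^0(L_1)\cdot H^0(KL_2^{-1})$. Here $KM^{-1}=A^l(x')$ with $l\le g-2$, and
its sections are the binary forms of degree $l$ multiplied by the equation of $x'$. All
of them are sums of such products. So the class is zero. \hfill$\square$

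\begin{corollary}\label{c:h1}
Let $S_0$ be a line subbundle of a stable bundle $E$. Then $h^1(M_0)\le g-1$. If equality
holds, then the dimension of $Q_{\delta_0}(E)$ at $S_0$ is less than $h^0(M_0)$.
\end{corollary}

{\sc Proof.} We have $h^1(M_0)=h^0(M_0)-\delta_0+g-1$ and $h^0(M_0)\le\delta_0$. In the
case of equality, Clifford's theorem gives $h^0(M_0)=\delta_0\le2$. For $\delta_0=1$
apply Lemma \ref{l:families}.

Suppose that there is an irreducible two-dimensional family of subbundles $S$ with
$\delta=2$. Then $\det E\otimes S^{-2}$ is the hyperelliptic pencil, so the class of $S$
is constant and $h^0(E\otimes S^{-1})\ge3$. Some nonzero section vanishes at a given
point. Since $E\otimes S^{-1}$ has slope $1$, this contradicts stability.
\hfill$\square$

\punct{The main lemma}
Let $G=\PGL_2$ and $\delta\ge4g$. Let $Y_\delta$ be the moduli space of nonsplit
extensions
\begin{equation}\label{eq:ext}
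0\to\cO\to\cE\to M\to0,\qquad\deg M=\delta .
\end{equation}
It is a smooth projective variety fibered over $\Pic^\delta X$ with fibers
$\P H^1(M^{-1})$. We denote the extension class by $e$. Since $H^1(M)=0$, the map
$p:Y_\delta\to\Bun$ given by $\P(\cE)$ is a chart. Up to a constant line,
\begin{equation}\label{eq:omegas}
p^*\omega=\Lambda(M)\otimes\Lambda(M^{-1}),\qquad\omega_p=\Lambda(M)^{-1}.
\end{equation}

\begin{lemma}\label{l:main}
Let $\kappa\ge1/2$, and let $f$ be an everywhere positive Schwartz $\kappa$-density on
the compact manifold $Y_\delta(F)$. Then $I_f$ is finite and continuous on the stable
locus.
\end{lemma}

{\sc Proof.} {\sc Step 1.} Let $B$ be a chart of the stable locus, with bundles
$P_\tau$, and let $\tau_0\in B(F)$. The scheme $Q_\delta(E)$ depends only on $\P(E)$.
Therefore we have a proper family $\cQ\to B$ of these schemes. The open part
$\cQ^\circ$ formed by subbundles is $Y_\delta\times_{\Bun}B$.

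If $\cQ$ has no $F$-points over $\tau_0$, then $I_f=0$ near $\tau_0$. Otherwise
$P_{\tau_0}$ has a section. After passing to an \'etale neighborhood of $\tau_0$, we may
then assume that $P_\tau=\P(E_\tau)$ for a family of vector bundles.

On $X\times\cQ$ we have the bundle $\cE=E_\tau\otimes S^{-1}$, its tautological section
$s$, and $M=\det\cE$. On $\cQ^\circ$ they give the extension \eqref{eq:ext}. Each $\cE$
is stable of slope at least $2g$, so it is globally generated and $H^1(\cE)=0$. Hence
$\cQ$ is fibered over $B\times\Pic^{\deg S}X$, with fibers the projective spaces
$\P H^0(\cE)$ of dimension $\delta+1-2g$. In particular $\cQ$ is smooth over $B$.

It suffices to estimate the integrand near a point $q_0\in\cQ(F)\setminus\cQ^\circ$ over
$\tau_0$. From now on $D$, $d\ge1$, $M_0$, and $\delta_0$ refer to $q_0$.

\step2 We find the singularity of the integrand. The zero scheme of $s$ in
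$X\times\cQ$ is a bundle of projective spaces over $X\times B\times\Pic^{\deg S}X$. Its
pushforward to $\cQ$ is a divisor with support $\cQ\setminus\cQ^\circ$, and this support
is irreducible in each geometric component. Let $R$ be a local equation of the divisor.
Computing $c_2(\cE)$, we see that the divisor has degree $\delta$ on $\P H^0(\cE)$.

On the same projective space $M$ is twisted by $\cO(2)$. So the bundles
$$
\Lambda(M),\qquad\Lambda(M^{-1}),\qquad\omega_{\cQ/B},\qquad\omega(P_\tau)
$$
have degrees $2(\delta+1-g)$, $2(\delta+g-1)$, $-(\delta+2-2g)$, and $0$, respectively.
The isomorphisms \eqref{eq:omegas} are defined on $\cQ^\circ$, so their divisors are
multiples of the divisor of $R$. Comparing degrees, we find that
$\Lambda(M)^{-1}\to\omega_{\cQ/B}$ has the divisor of $R$, and that
$\Lambda(M)\otimes\Lambda(M^{-1})\to\omega(P_\tau)$ has the divisor of $R^{-4}$.

Choose a Poincar\'e bundle $\cM$ locally on $\Pic^\delta X$. On $Y_\delta$ we have
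$M=\cM\otimes\ell$, where $\ell\subset H^1(\cM^{-1})$ is the tautological line. Up to a
factor pulled back from $\Pic^\delta X$, the density $f$ is a section of $|\ell|^\nu$, where
$$
\nu=(\kappa-1)\chi(M)-\kappa\chi(M^{-1})=(2\kappa-1)\delta+g-1 .
$$
Near $q_0$ we identify $M$ with $\cM$. The resulting frame of $\ell$ on $\cQ^\circ$ is the
vector $e\in H^1(\cM^{-1})$. Since $Y_\delta(F)$ is compact, the coefficient of $f$ in
this frame is $\asymp\|e\|^{-\nu}$. Thus, relative to frames that are smooth on $\cQ$,
\begin{equation}\label{eq:integrand}
f\asymp|R|^{1-4\kappa}\,\|e\|^{-\nu}
=|R|^{-1}\,\|e\|^{1-g}\,\bigl(|R|^{-2}\|e\|^{-\delta}\bigr)^{2\kappa-1}.
\end{equation}

\step3 We introduce the polynomials $a$ and $b$. Choose a rational function $z$ on $X$
that is regular, \'etale, and injective on the geometric points of $D$. Then divisors
close to $D$ correspond to monic polynomials $a$ close to some $a_0$, and their
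structure rings are $F[z]/(a)$.

Choose a sufficiently positive line bundle $L$ and a surjection $\xi:\cE\to L$ that
depends analytically on $q$ near $q_0$. We require that, at $q_0$, it is nonzero on the
fibers of $S_0\otimes S^{-1}$ at the points of $D$. The divisor of $\xi(s)$ consists of a
part close to $D$, given by a polynomial $a$, and a part that stays away from $D$. On the
first part, $s$ takes values in the line bundle $\ker\xi$. In a local frame this gives an
element $b\in F[z]/(a)$. At $q_0$ we have $a=a_0$ and $b=0$, and we can take
$R=\Res(a,b)$. Put
$$
T=T(a,b)=\|b^{-1}\|,
$$
where $b$ is regarded as the matrix of multiplication in $F[z]/(a)$. Then
$T\to\infty$ as $q\to q_0$, and
\begin{equation}\label{eq:RT}
|R|^{-1}\lesssim T^d .
\end{equation}

Outside the zeros of $\xi(s)$, the extension \eqref{eq:ext} is split by $\xi/\xi(s)$. Near
these zeros it is split by $\eta/\eta(s)$, where $\eta$ is a local projection onto
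$\ker\xi$. Hence $e$, as a functional on $H^0(KM)$, is
$$
e(\varphi)=\pm\sum_{\xi(s)=0}\res\frac{\varphi}{\xi(s)\,\eta(s)} .
$$
The zeros away from $D$ give a bounded contribution. The other zeros give, up to a unit,
the sum of the residues of $\varphi\,b^{-1}/a$ at the roots of $a$. The residue pairing on
$F[z]/(a)$ has determinant $\pm1$ in the monomial basis. The restriction
$H^0(KM)\to H^0(KM|_D)$ is onto, because $\deg M>d$. Therefore $\|e\|\asymp T$ near $q_0$.

Since $2d<\delta$, formulas \eqref{eq:integrand} and \eqref{eq:RT} now give
\begin{equation}\label{eq:bound}
f\lesssim|\Res(a,b)|^{-1}\,T^{1-g}.
\end{equation}

\step4 We describe the fibers of $\cQ$ in terms of $a$ and $b$. At $q_0$ there is an exact
sequence
$$
0\to M_0\to\cE/\cO s\to\cE|_D\to0,\qquad H^1(\cE/\cO s)=0 .
$$
The differential of $(a,b)$ along the fiber is the map
$H^0(\cE/\cO s)\to H^0(\cE|_D)$, up to an isomorphism of the target. So its kernel is
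$H^0(M_0)$, and its cokernel has dimension $h=h^1(M_0)$. The sections of the torsion
subsheaf of $\cE/\cO s$ already produce all variations of $a$.

Add $h^0(M_0)$ functions $y$, vanishing at $q_0$, so that $(a,b,y)$ is an immersion on the
fiber. We can then split the coefficients of $b$ as $b=(b',b'')$, with $b''\in F^h$, so
that near $q_0$ the fiber $\cQ_\tau$ is the graph of an analytic map,
\begin{equation}\label{eq:graph}
b''=\Psi(\tau,a,b',y).
\end{equation}

By Corollary \ref{c:h1}, $h\le g-1$. Suppose that $h=g-1$. The points with $\tau=\tau_0$,
$a=a_0$, $b=0$ are subsheaves vanishing on $D$, so they give distinct points of
$Q_{\delta_0}(E_{\tau_0})$ close to $S_0$. By the same corollary, some component
$\Psi_j(\tau_0,a_0,0,y)$ is not identically zero. After a linear change of $y$, the
Weierstrass preparation theorem writes $b''_j-\Psi_j$ as a unit times a monic polynomial
in $y_1$ of some degree $k$. Consequently
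\begin{equation}\label{eq:sublevel}
\operatorname{vol}\{y:\ \|b''-\Psi(\tau,a,b',y)\|\le t\}\lesssim t^{1/k},
\end{equation}
uniformly for $(\tau,a,b)$ near $(\tau_0,a_0,0)$ and for $y$ in a small ball.

\step5 We replace the graph by a tube around it. Let $\zeta\in F^h$ and
$\|\zeta\|\le c/T$, where $c$ is a small constant. Then
$b+(0,\zeta)=b\,\bigl(1+b^{-1}(0,\zeta)\bigr)$. So this shift of $b$ changes
$|\Res(a,b)|$ and $T$ only by bounded factors. The ball of such $\zeta$ has volume
$\asymp T^{-h}$. Averaging over it and using \eqref{eq:bound}, we obtain for a small
neighborhood $U$ of $q_0$ and any $\varepsilon>0$
$$
\int\limits_{U\cap\cQ_\tau}T^{\varepsilon}f\ \lesssim
\int\limits_{\|b''-\Psi\|\le C/T}|\Res(a,b)|^{-1}\,T^{\,h+1-g+\varepsilon}\,da\,db\,dy .
$$
On the right, $a$, $b$, $y$ are independent variables in a small box.

If $h\le g-2$, we drop the condition on the domain and put $k=1$. If $h=g-1$, we integrate
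in $y$ using \eqref{eq:sublevel}. In both cases we take $\varepsilon=1/(2k)$. By
\eqref{eq:RT}, the right-hand side is
$$
\lesssim\int|\Res(a,b)|^{-1}\,T^{-\varepsilon}\,da\,db
\lesssim\int|\Res(a,b)|^{\varepsilon/d-1}\,da\,db .
$$
This is finite by Proposition \ref{p:res}, and it does not depend on $\tau$.

Hence the integral of $f$ over $U\cap\cQ_\tau\cap\{|R|\le t\}$ is
$\lesssim t^{\varepsilon/d}$, uniformly in $\tau$. Away from $R=0$ the integrand is
continuous. Since $\cQ(F)\to B(F)$ is a proper submersion, a partition of unity shows
that $I_f$ is a locally uniform limit of continuous sections. \hfill$\square$

\punct{Proof of Theorem \ref{th:1}}
We use one general observation. For $f\ge0$, the section $I_f$, with values in
$[0,\infty]$, is lower semicontinuous. Indeed, on a chart $B$ it is the supremum of the
integrals of compactly supported truncations along the submersion
$(Y\times_{\Bun}B)(F)\to B(F)$. It follows that if $0\le f\le f_1$ and $I_{f_1}$ is finite
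and continuous, then so is $I_f$, because both $I_f$ and $I_{f_1-f}$ are lower
semicontinuous.

Let $G=\PGL_2$. By linearity we may assume that $f\ge0$ is supported in a small
neighborhood of a point $y\in Y(F)$.

Suppose that $P_y$ is semistable. Shrink $Y$ so that all its bundles are semistable, and
let $B$ be a chart of the stable locus. A nonzero map from a semistable vector bundle to a
stable one of the same rank and degree is an isomorphism. By the valuative criterion,
$Y\times_{\Bun}B\to Y\times B$ is proper. So the support of the integrand is proper over
$B(F)$, and $I_f$ is continuous.

Suppose that $P_y$ is unstable. Its Harder--Narasimhan reduction is defined over $F$, so
$P_y=\P(E)$ for a vector bundle $E$. For a sufficiently negative line bundle $S$, the
bundle $E\otimes S^{-1}$ has a nowhere vanishing section, and the resulting extension is
nonsplit. Thus $P_y$ is the image of a point of $Y_\delta(F)$ with $\delta\ge4g$. The
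product $Y\times_{\Bun}Y_\delta$ is smooth over both factors and has an $F$-point over
$y$. Lift $f$ to it, using a nonnegative compactly supported density of mass $1$ along the
fibers, and push the result to $Y_\delta$. By Tonelli's theorem this does not change
$I_f$. Now apply Lemma \ref{l:main} and the observation above.

Let $G=\SL_2$. A chart for $\SL_2$ is also a chart for $\PGL_2$, with the same $\omega$. The
fiber product $Y\times_{\Bun}B$ for $\SL_2$ is finite \'etale over the one for $\PGL_2$.
So the $\SL_2$-integral is the $\PGL_2$-integral with a bounded locally constant
multiplicity inserted. The same semicontinuity argument applies. \hfill$\square$

\punct{Proof of Theorem \ref{th:2}}
Fix $x\in X(F)$.

\step1 Let $V$ be a stable bundle of degree $1$. Consider an extension
$$
0\to\cO^m\to E\to V\to0
$$
given by $m$ linearly independent classes in $\Ext^1(V,\cO)$. We claim that $E$ is stable.
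Suppose that a proper subbundle $E'$ has positive degree. Since $\deg(E'\cap\cO^m)\le0$,
the image of $E'$ in $V$ has positive degree, so it is all of $V$. Then $E'\cap\cO^m$ has
degree $0$, so it is generated by a proper subspace of constant sections. The extension
splits modulo this subspace, which contradicts independence.

Starting from $\cO(x)$ and using this construction with one class at a time, we get a stable
$V$ of degree $1$ and of any rank. Take $V$ of rank $n-m$. Then
$\dim\Ext^1(V,\cO)=1+(n-m)(g-1)\ge m$ by the choice of $m$. So we obtain a stable bundle
$E\supset\cO^m$ of rank $n$ and degree $1$. Put $P_0=\P(E)$.

\step2 For $t\in F^{m-1}$ let $N_t\subset\cO^m$ be the line subbundle spanned by $(1,t)$.
Let $E_{\mu,t}$ be the pushout of the extension $0\to N_t\to E\to E/N_t\to0$ along the
multiplication of $N_t$ by $\mu\in F$. For $\mu\ne0$ we have an isomorphism
$\gamma_{\mu,t}:E\to E_{\mu,t}$.

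The graded pieces of $E_{\mu,t}$ do not depend on $\mu$, and they provide a frame of
$\omega(E_{\mu,t})$. The map $\gamma_{\mu,t}$ acts by $\mu$ on $\mathcal{H}om(E/N_t,N_t)$
and by $\mu^{-1}$ on its dual. These bundles have degrees $-1$ and $1$. So
$\gamma_{\mu,t}$ multiplies the frame by $\mu^{-2}$.

Choose a chart $Y$ with an $F$-point over $E_{0,0}$, and choose $f\ge0$ positive at this
point. The pullback of $Y$ to the space of parameters $(\mu,t)$ is smooth over that space.
Take a small compact neighborhood $\mathcal K$ of the chosen point in this pullback. For
small $(\mu,t)$, its slices $\mathcal K_{\mu,t}$ have $f$-mass bounded below in the above
frame. For $\mu\ne0$ we regard them, through $\gamma_{\mu,t}$, as subsets of $Y_{P_0}(F)$.
Then
\begin{equation}\label{eq:mass}
\int_{\mathcal K_{\mu,t}}f\gtrsim|\mu|^{2\kappa}.
\end{equation}

\step3 Trivialize the bundles of the chart at $x$, near the chosen point. Choose a basis of
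$E_x$ that extends the standard basis of $\cO^m$. Then a point of $\mathcal K_{\mu,t}$
determines an element of $\PGL_n(F)$. This element lies in
$$
\Omega\cdot\diag(\mu,1,\dots,1)\,u_t^{-1},
$$
where $\Omega$ is a fixed compact set, and $u_t$ is the identity matrix with its first
column replaced by $(1,t,0)$.

Suppose that $\mathcal K_{\mu,t}$ meets $\mathcal K_{\mu',t'}$. Then the identity matrix with
its first column replaced by $\bigl(\mu/\mu',\,(t'-t)/\mu',\,0\bigr)$ lies in a fixed compact
subset of $\PGL_n(F)$. Hence $|\mu|\asymp|\mu'|$ and $\|t-t'\|\lesssim|\mu|$.

Take $\mu_j=\mu_1^j$ with $|\mu_1|$ small. For each $j$ choose $\gtrsim|\mu_j|^{1-m}$ small
points $t$ at mutual distances at least $C|\mu_j|$, with $C$ large. The corresponding slices
are pairwise disjoint. By \eqref{eq:mass},
$$
I_f(P_0)\gtrsim\sum_j|\mu_j|^{2\kappa-(m-1)}=\infty .
$$
By lower semicontinuity, $I_f(P)\to\infty$ as $P\to P_0$. Very stable bundles form a dense
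Zariski open set \cite{Lau}, so they accumulate at $P_0$, and no continuous extension
exists. \hfill$\square$

\punct{A dual lemma}
From now on the ground field is $\C$, and $|\cdot|$ is the usual absolute value. Theorem
\ref{th:3} will follow from an estimate for the scheme $Q_{2g-3}(E)$, which is Serre dual
to $F_E$.

Let a germ $Z\subset\C^N$ be given by equations $\phi=(\phi_1,\phi_2,\dots)$. Let $c$ be the
supremum of those $\sigma\ge0$ for which $\|\phi\|^{-2\sigma}$ is integrable near the point;
we set $c=0$ if $\phi\equiv0$. Put $\jd Z=N-c$. This number does not depend on the embedding,
and $\jd(Z\times\C)=\jd Z+1$. We need three facts.

\smallskip

(J1) Let $Z$ be a scheme of finite type with $\jd Z\le\rho$ at all points. Then the scheme
$Z_l$ of its points over $\C[t]/(t^l)$ has dimension at most $l\rho$
(Musta\c t\u a \cite[Corollary 0.2]{Mus2}).

\smallskip

(J2) The number $\jd Z$ is upper semicontinuous when the point and the equations vary
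holomorphically (Demailly, Koll\'ar \cite[Theorem 0.2]{DK}).

\smallskip

(J3) Split the coordinates as $(a,w)$. Suppose that all equations are quasi-homogeneous of
degree $k$ in $w$, for positive weights with sum $\rho$. Then at $(a_0,0)$ either
$\jd Z\le N-\rho/k$, or $\jd Z$ does not exceed its value at some point $(a_0,w)\in Z$ with
$w\ne0$.

\smallskip

To see (J3), cut the $w$-space into weighted dyadic shells. The integral of
$\|\phi\|^{-2\sigma}$ over the $j$-th shell is $2^{-2j(\rho-k\sigma)}$ times the integral over
the initial shell, which is compact.

\begin{lemma}\label{l:dual}
Let $E_\tau$ be a holomorphic family of bundles of rank $2$ and odd degree over a manifold
$B$. Suppose that $E_\tau$ is not exceptional for $\tau$ in a dense subset of $B$. Let
$\cQ\to B$ be the family of the schemes $Q_{2g-3}(E_\tau)$. Then at every point of $\cQ$ with
$\delta_0>0$ we have
$$
\jd\cQ<\dim B+g-1 .
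$$
\end{lemma}

{\sc Proof.} We use induction on the number $d$ of zeros, for all families simultaneously.
The argument below includes the case $d=0$. Let the given point be $S_0(-D)\subset E_0$, and
write $\delta_0=2r+1$. Then $d=g-2-r$, so
\begin{equation}\label{eq:cliff}
h^0(M_0)+d\le g-1,
\end{equation}
with equality only if $M_0$ is extremal. The difference $\jd\cQ-\dim B$ does not change if we
multiply $B$ by a manifold. In particular we may assume that $\dim B>0$.

\step1 Near $\tau=0$, write $E_\tau$ as the smooth bundle $S_0\oplus S_0M_0$ with an operator
\begin{equation}\label{eq:dbar}
\bar\partial+\begin{pmatrix}\alpha&e\\ v&\gamma\end{pmatrix}.
\end{equation}
The entries depend holomorphically on $\tau$, and $\alpha,\gamma,v$ vanish at $\tau=0$. Choose
a space $\mathcal H$ of $M_0$-valued $(0,1)$-forms that represents $H^1(M_0)$ and whose
elements vanish near $D$.

Apply a lower unitriangular gauge transformation with entry $\eta$. Its effect on $v$,
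linearized at $\tau=0$, $\eta=0$, is $\pm\bar\partial\eta$. By the implicit function theorem in
Sobolev spaces, we can choose $\eta$ so that the new entry $v$ lies in $\mathcal H$. The
component of $\eta$ in $H^0(M_0)$ remains a free parameter. Thus, over the germ
$\widetilde B=B\times H^0(M_0)$, the family has the form \eqref{eq:dbar} with a holomorphic map
$v:\widetilde B\to\mathcal H$.

If $v\equiv0$, then every $E_\tau$ with $\tau$ near $0$ has a family of line subbundles with
$\delta=\delta_0$ of dimension $h^0(M_0)$. By our hypothesis $M_0$ is then not extremal. So
there are two cases:
\begin{itemize}
\item[(a)] $M_0$ is not extremal;
\item[(b)] $M_0$ is extremal and $v\not\equiv0$.
\end{itemize}

\step2 We degenerate the family. In case (b), let $k$ be the order of $v$ at $0$. Choose
coordinates $(y,y')$ on $\widetilde B$, with $y\in\C$, such that $v(y,0)=y^kv_0+\dots$ and
$v_0\ne0$. Substitute $(\varepsilon y,\varepsilon^2y')$ for $(y,y')$. In case (a), substitute
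$(\varepsilon^2y,\varepsilon^2y')$ and put $k=1$, $v_0=0$. In both cases we then conjugate by a
constant diagonal matrix, replacing $(e,v)$ by $(\varepsilon^ke,\varepsilon^{-k}v)$.

The resulting family is holomorphic in $\varepsilon$. For $\varepsilon\ne0$ it is isomorphic to
the original one. For $\varepsilon=0$ it does not depend on $y'$, and it is the family of
extensions
\begin{equation}\label{eq:limit}
0\to S_0M_0\to E'_y\to S_0\to0\qquad\text{with class }y^kv_0 .
\end{equation}
The subsheaf $S_0(-D)$ at the origin persists for all $\varepsilon$. Let $\cQ'\to\C$ be the
family of the schemes $Q_{2g-3}(E'_y)$. By (J2),
$$
\jd\cQ-\dim B\le\jd\cQ'-1 .
$$
It remains to prove that $\jd\cQ'<g$ at the point $S_0(-D)\subset E'_0$.

For $y\ne0$ the bundle $E'_y$ is not exceptional, by Lemma \ref{l:families}. Indeed, in case
(a) it is split and $M_0$ is not extremal. In case (b), \eqref{eq:limit} is its
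Harder--Narasimhan filtration and does not split, so $E'_y$ is indecomposable. Hence the
induction hypothesis applies to the points of $\cQ'$ with fewer than $d$ zeros.

\step3 We pass to residues. A subsheaf of $E'_y$ close to $S_0(-D)$ projects isomorphically onto
$S_0(-D')$, with $D'$ close to $D$. It is therefore a meromorphic splitting of \eqref{eq:limit}
with poles bounded by $D'$. Choose a coordinate $z$ and a frame of $M_0$ near $D$. Then $D'$ is
given by a monic polynomial $a$ of degree $d$, and the principal part of the splitting is a
fraction $b/a$ as in \eqref{eq:fraction}.

By Serre duality, a splitting with this principal part exists if and only if
\begin{equation}\label{eq:Z}
\sum_{a=0}\res\frac{\varphi\,b}{a}=y^k\,\langle v_0,\varphi\rangle
\qquad\text{for all }\varphi\in H^0(KM_0^{-1}),
\end{equation}
with the usual pairing, up to sign. It is unique up to $H^0(M_0)$. This description is valid
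over any base. So over a neighborhood of $a_0$, the polynomial of $D$, the space
$Z\times H^0(M_0)$ is an open part of $\cQ'$, where $Z\subset\C^{2d+1}$ is given by
\eqref{eq:Z} in the coordinates $(a,b,y)$.

At a point of $Z$ with $b\ne0$, the subsheaf has $\deg\gcd(a,b)<d$ zeros. By induction,
\begin{equation}\label{eq:away}
h^0(M_0)+\jd Z<g\qquad\text{at all points with }b\ne0 .
\end{equation}

\step4 We apply (J3) at the point $(a_0,0,0)$.

In case (a), take $w=b$ with all weights $1$, and treat $y$ as a parameter along with $a$. Then
$N-\rho/k=d+1$. Since \eqref{eq:cliff} is strict, $h^0(M_0)+d+1<g$.

In case (b), take $w=(b,y)$, where $y$ has weight $1$ and the coefficients of $b$ have weight
$k$. Then $N-\rho/k=d+1-1/k$, and $h^0(M_0)+d+1-1/k<g$ by \eqref{eq:cliff}. Since $v_0\ne0$,
every point of $Z$ with $w\ne0$ has $b\ne0$.

In both cases the other alternative of (J3) is covered by \eqref{eq:away}. Hence $\jd\cQ'<g$.
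\hfill$\square$

\punct{Proof of Theorem \ref{th:3}}
By the Lefschetz principle we may work over $\C$. Put $Q=Q_{2g-3}(E)$. The bundle $E$ is stable,
so it is not exceptional, and $\delta_0>0$ at all points of $Q$. By Lemma \ref{l:dual},
compactness of $Q$, (J2), and (J1),
\begin{equation}\label{eq:jets}
\dim Q_l<l(g-1)\qquad\text{for all }l\ge1 .
\end{equation}

Let $J=\Pic^0X$. Since $\chi(E)=1$, locally on $J$ the cohomology of $E\otimes L$ is computed,
compatibly with base change, by a matrix $\Phi(L):\cO^{k+1}\to\cO^k$. Over such an open set,
$$
F_E=\{(L,[v]):\Phi(L)v=0\}\subset J\times\P^k .
$$
By Serre duality, $H^1(E\otimes L)^*=\Hom(S,E)$ with $S=\det E\otimes L\otimes K^{-1}$. This
bundle $S$ has degree $1$, that is, $\delta=2g-3$. Therefore
$$
Q=\{(L,[w]):w\Phi(L)=0\}\subset J\times\P^{k-1}.
$$

For a jet $L\in J_l$, the matrix $\Phi(L)$ over $\C[t]/(t^l)$ has elementary divisors
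$t^{\lambda_1},\dots,t^{\lambda_k}$, where $l\ge\lambda_1\ge\dots\ge\lambda_k\ge0$. Let
$c_l(\lambda)$ be the codimension in $J_l$ of the set of jets of type $\lambda$, and put
$|\lambda|=\sum\lambda_i$. The fiber of $(F_E)_l$ over such a jet has dimension $|\lambda|$.

Let $\lambda\ne0$ occur, and put $l'=\lambda_1$. Truncation to $J_{l'}$ preserves the type
$\lambda$, so $c_l(\lambda)\ge c_{l'}(\lambda)$. Over a jet of type $\lambda$ in $J_{l'}$, the
fiber of $Q_{l'}$ is nonempty and has dimension $|\lambda|-l'$. By \eqref{eq:jets},
$$
l'g-c_{l'}(\lambda)+|\lambda|-l'<l'(g-1).
$$
Hence $c_l(\lambda)>|\lambda|$. It follows that the part of $(F_E)_l$ lying over the jets with
$\lambda\ne0$ has dimension less than $lg$.

The remaining part is isomorphic to $U_l$, where $U\subset J$ is the open set on which $\Phi$ is
surjective. This set is nonempty, because $c_1(\lambda)>0$ for $\lambda\ne0$. On the other hand,
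$(F_E)_l$ is locally defined by $lk$ equations in a smooth variety of dimension $l(g+k)$. So
each of its components has dimension at least $lg$. Therefore $(F_E)_l$ is irreducible of
dimension $lg$ for every $l$.

For $l=1$ we see that $F_E$ is an irreducible local complete intersection of dimension $g$. It is
reduced, since it is Cohen--Macaulay and isomorphic to $U$ over $U$. By Musta\c t\u a's theorem
\cite[Theorem 0.1]{Mus1}, a local complete intersection variety has rational singularities if all
its jet schemes are irreducible. This completes the proof. \hfill$\square$

\end{document}
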